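\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ggo}{\mathfrak{g}}
\newcommand{\sug}{\mathfrak{su}}
\newcommand{\spg}{\mathfrak{sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spe}{\mathrm{Sp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{sc}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Left invariant Einstein metrics on $S^3\times S^3$]{There are only two left invariant Einstein metrics on $S^3\times S^3$}
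\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simply connected homogeneous Einstein manifolds of dimension at most six have been classified with one exception, the left invariant metrics on $S^3\times S^3$. Two Einstein metrics are known on this group, the product metric and the nearly K\"ahler one, and further examples had been excluded only under additional symmetry assumptions. We prove that there are no others, up to isometry and scaling, which completes the classification in dimension six. The proof proceeds by varying the Lie bracket and uses no computer algebra. It also shows that every $\Spe(n+1)\times\Spe(n'+1)$-invariant Einstein metric on $S^{4n+3}\times S^{4n'+3}$ has an extra $\Spe(1)$ of isometries.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A homogeneous Riemannian manifold satisfying the Einstein equation $\Ric=cg$ is compact if $c>0$, flat if $c=0$ (see \cite[7.61]{Bss}) and noncompact if $c<0$. The central problem of the subject is to classify these manifolds, beginning with the low dimensions (see the survey \cite{Jbl}).

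For $c<0$, B\"ohm and Lafuente \cite{BL} proved Alekseevskii's conjecture, so all examples are solvmanifolds. By the work of Heber \cite{Hbr} and Lauret \cite{Lrt}, their classification amounts to deciding which nilpotent Lie algebras are Einstein nilradicals. Will showed that all of them are in dimension six \cite{Wll1}, while in dimension nine there are whole curves which are not \cite{Wll2}. The Einstein solvmanifolds of dimension six are listed in \cite{NN}.

For $c>0$, the simply connected examples were classified in dimension four by Jensen \cite{Jns1}, in dimension five by Alekseevsky, Dotti and Ferraris \cite{ADF}, and in dimension seven by Nikonorov \cite{Nkn}. In dimension six, Nikonorov and Rodionov \cite{NR} settled every case except that of left invariant metrics on $\SU(2)\times\SU(2)=S^3\times S^3$. These form a $21$-dimensional space, and on it the Einstein equation is a large polynomial system. It is proved in \cite{NR} that a solution invariant under a circle of inner automorphisms is homothetic either to the product of round metrics or to the nearly K\"ahler metric, also known as Jensen's metric. Belgun, Cort\'es, Haupt and Lindemann \cite{BCHL} obtained the same conclusion, with the help of computer algebra, whenever the isotropy group of the metric in the group of motions is neither trivial nor $\mathbb{Z}_2$. The general case remained open.

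In this paper we solve the problem without any symmetry assumption. Identify $\sug(2)$ with $\RR^3$ endowed with the cross product, and write the elements of $\sug(2)\oplus\sug(2)$ as pairs $(X,Y)$. We prove in Theorem \ref{main} that, up to inner automorphisms, the left invariant metrics with $\Ric=\frac12 g$ are exactly
\begin{equation}\label{list}
\begin{array}{ll}
g_0=|X|^2+|Y|^2, & g_1=|X|^2+|X-Y|^2,\\[3pt]
g_2=|Y|^2+|X-Y|^2, & g_J=\tfrac59\left(|X|^2+|Y|^2+|X-Y|^2\right).
\end{array}
\end{equation}
The first three are isometric to each other, and $g_J$ is the nearly K\"ahler metric. The classification of simply connected homogeneous Einstein $6$-manifolds is thereby complete (Corollary \ref{six}).

We borrow from the noncompact theory the device of varying the Lie bracket instead of the inner product (see \cite{Hbr,Lrt,Wll2}). We put the inner product in a normal form with three parameters and describe the bracket by two of Milnor's symmetric matrices \cite{Mln}. The scalar curvature is then a quadratic form in these matrices, and Bochner's inequality is strong enough to force both of them to be diagonal. The remaining nine equations are solved by a monotonicity argument. In the last section the method is extended to products of spheres of any dimensions congruent to $3$ modulo $4$.

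\section{Preliminaries}\label{pre}

Left invariant metrics on a Lie group are identified with inner products $g$ on its Lie algebra $\ggo$. Assume that $\ggo$ is unimodular, let $B$ be its Killing form and let $\{u_a\}$ be a $g$-orthonormal basis. If $S(\cdot)$ denotes the symmetric part of an operator, then (see \cite[7.38, 7.39]{Bss})
\begin{align}
\Ric(Z,Z)&=-\tr S(\ad Z)^2+\tfrac14\sum_{a,b}g([u_a,u_b],Z)^2,\label{ric}\\
\scal(g)&=-\tfrac12\sum_a B(u_a,u_a)-\tfrac14\sum_{a,b}g([u_a,u_b],[u_a,u_b]).\label{sc}
\end{align}

From now on $\ggo=\ggo_1\oplus\ggo_2$, where each $\ggo_i$ is $(\RR^3,\times)$. The automorphisms of $\ggo$ preserving both ideals form the group $\SO(3)\times\SO(3)$ of inner automorphisms. By Bochner's theorem the Einstein constant of an invariant metric on a compact homogeneous space of a semisimple group is positive, and we normalize it to be $\frac12$.

The differential of $\scal$ at $g$ is $h\mapsto-\la\Ric,h\ra_g$ (see \cite{Jns2}, \cite[4.23]{Bss}). Hence $\Ric=\frac12g$ if and only if $g$ is a critical point of
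\begin{equation}\label{F}
F(g)=\scal(g)+\tfrac12\log\det g,
\end{equation}
where the determinant is taken in the canonical basis of $\ggo$.

We will use the following description of $3$-dimensional brackets, due to Milnor \cite[Section 4]{Mln}. The unimodular Lie brackets on $\RR^3$ are those of the form
$$
\mu_L(x,u)=L(x\times u),\qquad L=L^t.
$$
The Killing form of $\mu_L$ has matrix $-2\cof L$, where $\cof L$ is the cofactor matrix. A rotation of the basis conjugates $L$, and replacing the basis by its negative changes $L$ to $-L$. If $L>0$, then
\begin{equation}\label{T}
T=(\det L)^{1/2}L^{-1/2}
\end{equation}
is an isomorphism from $(\RR^3,\mu_L)$ onto $(\RR^3,\times)$, since $Tx\times Tu=(\det T)T^{-1}(x\times u)$. Note that $\det T=\det L$.

Finally, we recall the reduction of the six-dimensional problem to $S^3\times S^3$.

\begin{theorem}\cite{NR}\label{NRthm}
A compact simply connected homogeneous Einstein manifold of dimension six is homothetic to one of the following: a symmetric space, $\CC P^3$ with its squashed metric, $\SU(3)/T^2$ with its standard or its K\"ahler-Einstein metric, or $\SU(2)\times\SU(2)$ with some left invariant Einstein metric.
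\end{theorem}

Whenever the letters $i,j,k$ appear together they are distinct elements of $\{1,2,3\}$. Inequalities between vectors of $\RR^2$ are understood componentwise.

\section{A family of Lie brackets}

For $\rho=(\rho_1,\rho_2,\rho_3)\in(-1,1)^3$ we set
$$
w_i=\frac{1}{1-\rho_i^2}\geq1,\qquad \delta=\rho_1\rho_2\rho_3,
$$
and we consider on $\RR^6=\RR^3\oplus\RR^3$ the inner product
\begin{equation}\label{ip}
|(x,y)|_\rho^2=\sum_i w_i\left(x_i^2+y_i^2-2\rho_ix_iy_i\right).
\end{equation}
Its determinant is $w_1w_2w_3$, and the dual inner product on covectors is
\begin{equation}\label{dual}
|(\xi,\eta)|_\rho^2=\sum_i\left(\xi_i^2+\eta_i^2+2\rho_i\xi_i\eta_i\right).
\end{equation}
Given positive definite symmetric $3\times3$ matrices $L,L'$, we endow $\RR^6$ with the Lie bracket $\mu_L\oplus\mu_{L'}$. The maps $T,T'$ of (\ref{T}) give an isomorphism onto $\ggo$, and we denote by $g(L,L',\rho)$ the inner product on $\ggo$ corresponding to (\ref{ip}). It depends smoothly on $(L,L',\rho)$, and
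\begin{equation}\label{det}
\det g(L,L',\rho)=\frac{w_1w_2w_3}{(\det L\,\det L')^2}.
\end{equation}

\begin{lemma}\label{normal}
Up to an inner automorphism, every inner product on $\ggo$ is of the form $g(L,L',\rho)$.
\end{lemma}

\begin{proof}
Consider the dual inner product on $\ggo^*=\ggo_1^*\oplus\ggo_2^*$, and choose an orthonormal basis of each of the two summands. In the dual bases, the brackets of $\ggo_1$ and $\ggo_2$ are $\mu_L$ and $\mu_{L'}$ for some symmetric $L,L'$. These matrices are definite because the Killing form is negative definite. After changing the sign of the bases if necessary, they are positive definite.

By the singular value decomposition, we can now rotate each basis so that the matrix of inner products between the two bases becomes $\diag(\rho_1,\rho_2,\rho_3)$, where the $\rho_i$ may have either sign. We have $|\rho_i|<1$ by the Cauchy-Schwarz inequality. The dual inner product is now (\ref{dual}). Thus the given inner product differs from $g(L,L',\rho)$ by an automorphism of $\ggo$ preserving both ideals.
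\end{proof}

We write $L=D+E$ and $L'=D'+E'$, where $D=\diag(l_1,l_2,l_3)$ and $D'=\diag(l_1',l_2',l_3')$ are the diagonal parts, and we put
$$
N_i=l_i^2+l_i'^2-2\delta\, l_il_i'.
$$

\begin{lemma}\label{scal}
The scalar curvature of $g(L,L',\rho)$ is
\begin{equation}\label{scform}
\scal=\sum_{i<j}\left(l_il_j+l_i'l_j'\right)-\tfrac12\sum_iw_iN_i-q(E,E'),
\end{equation}
where $q$ is a quadratic form, depending on $\rho$, such that
\begin{equation}\label{qpos}
q(E,E')\geq\tr E^2+\tr E'^2.
\end{equation}
\end{lemma}

\begin{proof}
We evaluate (\ref{sc}) on $\RR^6$, contracting indices by means of (\ref{dual}). The two ideals are orthogonal for $B$, and (\ref{dual}) restricts to the canonical inner product on each summand. So the first term of (\ref{sc}) is
$$
\tr\cof L+\tr\cof L'=\sum_{i<j}\left(l_il_j-L_{ij}^2+l_i'l_j'-L_{ij}'^2\right).
$$
Let $\{e_a\}$ and $\{e_a'\}$ be the canonical bases of the two copies of $\RR^3$. If $(b,c,d)$ is a cyclic permutation of $(1,2,3)$, then $[e_c,e_d]=Le_b$ and $[e_c',e_d']=L'e_b'$; we put $\tilde\rho_b=\rho_c\rho_d$. All brackets between the two ideals vanish, so the second term of (\ref{sc}) is
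\begin{multline*}
-\tfrac12\sum_b\left(|Le_b|_\rho^2+|L'e_b'|_\rho^2+2\tilde\rho_b\la Le_b,L'e_b'\ra_\rho\right)\\
=-\tfrac12\sum_{a,b}w_a\left(L_{ab}^2+L_{ab}'^2-2\rho_a\tilde\rho_bL_{ab}L_{ab}'\right).
\end{multline*}
The terms with $a=b$ give $-\frac12\sum w_iN_i$. For $(a,b)=(i,j)$ we have $w_i\rho_i\tilde\rho_j=w_i\rho_i^2\rho_k=(w_i-1)\rho_k$. Therefore (\ref{scform}) holds with
$$
q=\sum_{i<j}\Big(2\big(L_{ij}^2+L_{ij}'^2\big)+\tfrac12(w_i+w_j-2)\big(L_{ij}^2+L_{ij}'^2-2\rho_kL_{ij}L_{ij}'\big)\Big).
$$
The first summands add up to $\tr E^2+\tr E'^2$. The others are nonnegative, since $w_i,w_j\geq1$ and $|\rho_k|<1$.
\end{proof}

By (\ref{det}), the function (\ref{F}) becomes
\begin{equation}\label{FL}
F=\scal-\log\det L-\log\det L'+\tfrac12\sum_i\log w_i.
\end{equation}
If $g(L,L',\rho)$ satisfies $\Ric=\frac12g$, then all the partial derivatives of (\ref{FL}) vanish at $(L,L',\rho)$.

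\section{Einstein metrics are diagonal}

Throughout this section and the next, $g=g(L,L',\rho)$ satisfies $\Ric=\frac12g$. We begin with Bochner's lower bound for the Hodge Laplacian on coclosed one-forms, which in our setting is a direct consequence of (\ref{ric}).

\begin{lemma}\label{bochner}
$L\geq I$ and $L'\geq I$.
\end{lemma}

\begin{proof}
Let $Z$ be the vector dual to a covector $(\xi,0)$. By (\ref{dual}) we have $|Z|_\rho^2=|\xi|^2$ and $\sum_{a,b}g([u_a,u_b],Z)^2=2|L\xi|^2$. Hence (\ref{ric}) gives
\begin{equation}\label{boch}
\Ric(Z,Z)\leq\tfrac12|L\xi|^2.
\end{equation}
Thus $|\xi|\leq|L\xi|$ for all $\xi$, and since $L>0$ this means that $L\geq I$. The same argument applies to $L'$.
\end{proof}

\begin{proposition}\label{diagonal}
$L$ and $L'$ are diagonal.
\end{proposition}

\begin{proof}
The derivative of $F(D+tE,D'+tE',\rho)$ vanishes at $t=1$. By (\ref{scform}) and (\ref{FL}), this says that
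\begin{equation}\label{off}
2q(E,E')=-\tr(L^{-1}E)-\tr(L'^{-1}E').
\end{equation}
Now $\tr(D^{-1}E)=0$ and $L^{-1}-D^{-1}=-L^{-1}ED^{-1}$, so that
\begin{equation}\label{res}
-\tr(L^{-1}E)=\tr(L^{-1}ED^{-1}E).
\end{equation}
By Lemma \ref{bochner}, $L\geq I$, and hence also $D\geq I$. As $ED^{-1}E$ is positive semidefinite,
$$
\tr(L^{-1}ED^{-1}E)\leq\tr(ED^{-1}E)\leq\tr E^2.
$$
The same holds for $L'$. Together with (\ref{qpos}) and (\ref{off}), this yields
$$
2\left(\tr E^2+\tr E'^2\right)\leq\tr E^2+\tr E'^2,
$$
and so $E=E'=0$.
\end{proof}

\begin{remark}
It follows that every left invariant Einstein metric is invariant under a group $\mathbb{Z}_2\times\mathbb{Z}_2$ of inner automorphisms. One could therefore conclude by invoking the computer assisted result of \cite{BCHL}. We give a direct argument instead.
\end{remark}

\section{The classification}\label{class}

Let us introduce
$$
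z_i=\begin{pmatrix}l_i\\ l_i'\end{pmatrix},\qquad
z_i^{-1}=\begin{pmatrix}1/l_i\\ 1/l_i'\end{pmatrix},\qquad
J=\begin{pmatrix}1&-\delta\\-\delta&1\end{pmatrix},\qquad
P_i=w_iN_i-1,
$$
so that $N_i=\la Jz_i,z_i\ra$. Recall that $l_i,l_i'\geq1$. The vanishing of $\partial F/\partial l_i$ and $\partial F/\partial l_i'$ reads
\begin{equation}\label{eqz}
w_iJz_i=z_j+z_k-z_i^{-1}.
\end{equation}
Since $\rho_i\,\partial w_i/\partial\rho_i=2w_i(w_i-1)$ and $\rho_i\,\partial\delta/\partial\rho_i=\delta$, the vanishing of $\rho_i\,\partial F/\partial\rho_i$ reads
\begin{equation}\label{eqw}
(w_i-1)P_i=\delta\sum_aw_al_al_a'.
\end{equation}
Note that the right hand side of (\ref{eqw}) does not depend on $i$. From (\ref{eqz}) we obtain
\begin{equation}\label{P}
Jz_i>0,\qquad P_i=\la z_i,z_j+z_k\ra-3\geq1.
\end{equation}
In particular, (\ref{eqw}) implies that either $\rho=0$, or else $\delta>0$ and all $w_i>1$.

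\begin{lemma}\label{mono}
If $w_i\geq w_j$, then $z_i\leq z_j$ and $w_jz_j\leq w_iz_i$. In particular, $w_i=w_j$ implies $z_i=z_j$.
\end{lemma}

\begin{proof}
Let $C=\diag\big(1-\frac{1}{l_il_j},\,1-\frac{1}{l_i'l_j'}\big)$, which has nonnegative entries. Subtracting the equations (\ref{eqz}) for $i$ and $j$ gives $w_iJz_i-w_jJz_j=C(z_j-z_i)$. It follows that
\begin{align}
(w_jJ+C)(z_j-z_i)&=(w_i-w_j)Jz_i,\label{m1}\\
(w_jJ+C)(w_iz_i-w_jz_j)&=(w_i-w_j)Cz_i.\label{m2}
\end{align}
Both right hand sides are $\geq0$. Since $0\leq\delta<1$, the matrix $w_jJ+C$ has positive diagonal entries, nonpositive off-diagonal entries and positive determinant. Its inverse therefore has nonnegative entries, and the lemma follows.
\end{proof}

\begin{proposition}\label{equal}
$w_1=w_2=w_3$ and $z_1=z_2=z_3$.
\end{proposition}

\begin{proof}
Order the indices so that $w_1\geq w_2\geq w_3$. By Lemma \ref{mono}, it is enough to rule out $w_1>w_3$, so let us assume this inequality. Then $\delta>0$. Put $r=\rho_3^2=(w_3-1)/w_3$. We have
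\begin{equation}\label{r}
r\leq\delta^{2/3}\leq\frac{1+2\delta}{3}.
\end{equation}
We will bound $P_1$ from both sides.

By (\ref{eqw}) and (\ref{P}),
$$
(w_1-w_3)P_1=(w_3-1)(P_3-P_1)=(w_3-1)\la z_2,z_3-z_1\ra.
$$
Lemma \ref{mono} gives $w_3(z_3-z_1)\leq(w_1-w_3)z_1$, and therefore $P_1\leq r\la z_1,z_2\ra$. It also gives $z_2\leq z_3$, so $2\la z_1,z_2\ra\leq P_1+3$. Using (\ref{r}) we obtain
\begin{equation}\label{upper}
P_1\leq\frac{3r}{2-r}\leq\frac{3(1+2\delta)}{5-2\delta}.
\end{equation}

On the other hand, $N_1=(1-\delta)(l_1^2+l_1'^2)+\delta(l_1-l_1')^2\geq2(1-\delta)$, that is,
\begin{equation}\label{w1}
P_1+1\geq2w_1(1-\delta).
\end{equation}
Since $\delta\leq|\rho_1|^3$, we have
$$
w_1(1-\delta)\geq\frac{1-|\rho_1|^3}{1-\rho_1^2}=1+\frac{\rho_1^2}{1+|\rho_1|}\geq1+\frac r2,
$$
and so $P_1\geq1+r$.

If $\delta\leq\frac12$, then $r\leq\frac23$ by (\ref{r}). Hence $(1+r)(2-r)-3r=2-2r-r^2>0$, which contradicts (\ref{upper}).

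Suppose now that $\delta>\frac12$. The product of the two components of $Jz_a$ is positive and equals $(1-\delta^2)l_al_a'-\delta N_a$. Thus
\begin{equation}\label{ll}
\delta\, w_al_al_a'>\frac{\delta^2}{1-\delta^2}\,w_aN_a,\qquad a=1,2,3.
\end{equation}
Moreover $w_aN_a=P_a+1\geq P_1+1$, because $(w_a-1)P_a$ is independent of $a$. Substituting (\ref{w1}) and (\ref{ll}) into (\ref{eqw}) for $i=1$, we get
$$
\left(\frac{P_1+1}{2(1-\delta)}-1\right)P_1>\frac{3\delta^2}{1-\delta^2}\,(P_1+1).
$$
We multiply by $2(1-\delta)/(P_1+1)$ and use that $2P_1\geq P_1+1$, to find
$$
P_1>\frac{6\delta^2}{1+\delta}+1-\delta=\frac{1+5\delta^2}{1+\delta}.
$$
This contradicts (\ref{upper}) again, since for $\frac12<\delta<1$,
\begin{equation}\label{poly}
\frac{1+5\delta^2}{1+\delta}-\frac{3(1+2\delta)}{5-2\delta}=\frac{(1-\delta)(2\delta-1)(5\delta-2)}{(1+\delta)(5-2\delta)}>0.
\end{equation}
The proposition is proved.
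\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
A left invariant metric on $\SU(2)\times\SU(2)$ satisfies $\Ric=\frac12g$ if and only if it is, up to an inner automorphism, one of the four metrics in {\rm(\ref{list})}. Up to isometry and scaling there are exactly two left invariant Einstein metrics, namely $g_0$ and $g_J$.
\end{theorem}

\begin{proof}
Let $g$ satisfy $\Ric=\frac12g$. By Lemma \ref{normal} and Propositions \ref{diagonal} and \ref{equal}, we may assume that $g=g(lI,l'I,\rho)$ with $|\rho_1|=|\rho_2|=|\rho_3|=t$ and $\delta\geq0$. After a rotation by $\pi$ about a coordinate axis of the second factor, if necessary, $\rho_1=\rho_2=\rho_3=t$. Then $T=lI$ and $T'=l'I$, so
\begin{equation}\label{iso}
g=\frac{1}{1-t^2}\left(\frac{|X|^2}{l^2}+\frac{|Y|^2}{l'^2}-\frac{2t\,\la X,Y\ra}{l\,l'}\right).
\end{equation}

If $t=0$, then (\ref{eqz}) gives $l=l'=1$, and $g=g_0$. Assume that $t>0$, and put $a=l^2$, $b=l'^2$ and $p=t\,l\,l'$. Equations (\ref{eqz}) and (\ref{eqw}) become
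\begin{equation}\label{three}
(2t^2-1)a=(2t^2-1)b=t^2p+t^2-1,\qquad 2a+2b-3=3p.
\end{equation}

If $t^2=\frac12$, then $p=1$, so $ab=2$ and $a+b=3$. Hence $\{a,b\}=\{1,2\}$, and (\ref{iso}) is $g_1$ or $g_2$.

If $t^2\neq\frac12$, then $a=b$ and $p=ta$. After dividing the first equation by $1-t$, (\ref{three}) reduces to
$$
(1+t-t^2)a=1+t,\qquad(4-3t)a=3.
$$
Thus $3(1+t-t^2)=(1+t)(4-3t)$, which gives $t=\frac12$ and $a=\frac65$. In this case (\ref{iso}) is $g_J$.

Conversely, $g_0$ is a product of round metrics with $\Ric=-\frac14B=\frac12g_0$. Its pullback by the diffeomorphism $(x,y)\mapsto(x,yx^{-1})$ is left invariant and equals $g_1$, and $g_2$ is obtained from $g_1$ by exchanging the factors. The inner products (\ref{iso}), with $l,l'>0$ and $|t|<1$, are all those which are invariant under the diagonal $\SO(3)$. By (\ref{three}), $g_J$ is a critical point of $F$ among them. Since its Ricci tensor has the same invariance, $g_J$ is Einstein.

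Finally, $g_0$ and $g_J$ have the same Einstein constant but different volumes, as $\det g_0=1$ and $\det g_J=(25/27)^3$. Hence they are not homothetic.
\end{proof}

Combining Theorems \ref{NRthm} and \ref{main} with the list of compact symmetric spaces, we obtain the following.

\begin{corollary}\label{six}
Every compact simply connected homogeneous Einstein manifold of dimension six is homothetic to one of the following eleven spaces:
\begin{itemize}
\item[(i)] $S^6$, $\CC P^3$, $\SO(5)/(\SO(2)\times\SO(3))$, $S^2\times S^4$, $S^2\times\CC P^2$, $S^3\times S^3$ or $S^2\times S^2\times S^2$, with its symmetric Einstein metric;
\item[(ii)] $\CC P^3$, $\SU(3)/T^2$ or $S^3\times S^3$, with its homogeneous strictly nearly K\"ahler metric;
\item[(iii)] $\SU(3)/T^2$ with its K\"ahler-Einstein metric.
\end{itemize}
\end{corollary}

Here (ii) consists of the squashed metric, the standard metric and $g_J$, respectively. By \cite{BL} and \cite[7.61]{Bss}, the other simply connected homogeneous Einstein $6$-manifolds are flat $\RR^6$ and the solvmanifolds listed in \cite{NN}.

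\section{Other products of spheres}

Let $n,n'\geq0$, and consider
$$
M=S^{4n+3}\times S^{4n'+3}=G/H,\qquad G=\Spe(n+1)\times\Spe(n'+1),\quad H=\Spe(n)\times\Spe(n').
$$
The isotropy representation is $\ggo\oplus\HH^n\oplus\HH^{n'}$, where $\ggo=\spg(1)\oplus\spg(1)$ is the trivial part. For $n,n'\geq1$ the invariant metrics therefore depend on $23$ parameters: an inner product $g$ on $\ggo$, and the scales of the two factors of the base $\HH P^n\times\HH P^{n'}$. The group $\Spe(1)\times\Spe(1)$ acts on $M$ by right multiplication. This action fixes the scales and changes $g$ by inner automorphisms.

The homogeneous Einstein metrics on a single sphere were classified by Ziller \cite{Zll}, and those invariant under $\Spe(n+1)$ have round Hopf fibres. The following is an analogue for two spheres. It reduces the Einstein equation to five unknowns; we do not count the solutions of the reduced system when $(n,n')\neq(0,0)$.

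\begin{theorem}\label{spheres}
Up to the right action of $\Spe(1)\times\Spe(1)$, every $G$-invariant Einstein metric on $M$ is invariant under the diagonal subgroup $\Spe(1)$.
\end{theorem}

\begin{proof}
The fibres of $M\to\HH P^n\times\HH P^{n'}$ are totally geodesic. The square of the curvature of the connection is an $\operatorname{Ad}$-invariant tensor in $(\ggo_1\otimes\ggo_1)\oplus(\ggo_2\otimes\ggo_2)$. By O'Neill's formula \cite[9.37]{Bss}, the scalar curvature of $M$ is therefore that of the base plus
$$
\scal(g)-\beta\tr(g|_{\ggo_1})-\beta'\tr(g|_{\ggo_2}),
$$
where traces are taken in the canonical bases, and $\beta,\beta'\geq0$ depend only on the metric of the base.

Normalize the Einstein constant to be $\frac12$, and assume that $g=g(L,L',\rho)$. With $W=\diag(w_1,w_2,w_3)$, it follows from (\ref{T}) that $g$ is a critical point of
$$
\tilde F=F-\beta\,\frac{\tr(WL)}{\det L}-\beta'\,\frac{\tr(WL')}{\det L'}.
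$$
We must show that $L,L'$ are scalar, that the $w_i$ are equal and that $\delta\geq0$, for then $g$ takes the form (\ref{iso}). Put
$$
\varepsilon=\beta/\det L,\qquad\kappa=1-\varepsilon\tr(WL),
$$
and define $\varepsilon',\kappa'$ likewise. Everything said below about $L$ also holds for $L'$.

We first diagonalize. Varying $g$ in the direction $(\xi,0)\otimes(\xi,0)$ gives $\Ric_g(Z,Z)+\varepsilon\la L\xi,\xi\ra=\frac12|\xi|^2$, with $Z$ as in Lemma \ref{bochner}. By (\ref{boch}), the least eigenvalue $\lambda$ of $L$ satisfies
\begin{equation}\label{star}
\lambda^2+2\varepsilon\lambda\geq1,\qquad\text{and hence}\qquad\kappa\leq1-3\varepsilon\lambda\leq\lambda^2.
\end{equation}
Equation (\ref{off}) is replaced by $2q=-\kappa\tr(L^{-1}E)-\kappa'\tr(L'^{-1}E')$. Since $L,D\geq\lambda I$, (\ref{res}) and (\ref{star}) give $-\kappa\tr(L^{-1}E)\leq\tr E^2$. Thus $E=E'=0$ as before.

Let $\epsilon=(\varepsilon,\varepsilon')^t$ and $s_i=w_i\la\epsilon,z_i\ra\geq0$, and redefine $P_i=w_iN_i+2s_i-1$. Then (\ref{eqw}) holds unchanged, while the first component of (\ref{eqz}) becomes
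\begin{equation}\label{eqz2}
w_i(l_i-\delta l_i')=l_j+l_k-\frac{\kappa}{l_i}-w_i\varepsilon
=\frac{l_i(l_j+l_k)-1+\varepsilon(w_jl_j+w_kl_k)}{l_i}.
\end{equation}
By (\ref{star}) the last expression is positive. Therefore
$$
Jz_i>0,\qquad P_i=\la z_i,z_j+z_k\ra-3+2s_i+s_j+s_k.
$$
If $\delta\leq0$, then $N_i\geq l_i^2+l_i'^2$, so $P_i\geq1$ by (\ref{star}), and (\ref{eqw}) forces $\rho=0$. If $\delta>0$, then (\ref{eqw}) gives $w_i>1$ and $P_i>0$ for all $i$.

Lemma \ref{mono} remains true. Indeed, take $C=\diag\big(1-\frac{\kappa}{l_il_j},\,1-\frac{\kappa'}{l_i'l_j'}\big)$, which has nonnegative entries by (\ref{star}). By (\ref{eqz2}), the right hand sides of (\ref{m1}) and (\ref{m2}) become
$$
(w_i-w_j)(Jz_i+\epsilon)\qquad\text{and}\qquad(w_i-w_j)(Cz_i-w_j\epsilon).
$$
The first component of $Cz_i-w_j\epsilon$ is $\big(l_il_j-1+\varepsilon(w_il_i+w_kl_k)\big)/l_j$, which is nonnegative by (\ref{star}), and similarly for the second. So the same proof applies. It also shows that $w_i\geq w_j$ implies $s_i\geq s_j$.

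It remains to rule out $w_1\geq w_2\geq w_3$ with $w_1>w_3$. We follow the proof of Proposition \ref{equal}. Now
$$
P_3-P_1=\la z_2,z_3-z_1\ra+s_3-s_1\leq\la z_2,z_3-z_1\ra,
$$
so again $P_1\leq r\la z_1,z_2\ra$. Since $2\la z_1,z_2\ra\leq P_1+3-2s_1$ and $P_1>0$, we get
\begin{equation}\label{upper2}
P_1\leq(3-2s_1)\frac{r}{2-r}\leq(3-2s_1)\frac{1+2\delta}{5-2\delta}.
\end{equation}
By (\ref{star}), $l_1^2+l_1'^2\geq2-2\la\epsilon,z_1\ra$, so (\ref{w1}) improves to
\begin{equation}\label{w2}
P_1+1-2\delta s_1\geq2w_1(1-\delta).
\end{equation}
In particular $P_1\geq1+r$, which excludes $\delta\leq\frac12$ as before.

Let $\delta>\frac12$. Inequality (\ref{ll}) still holds, and $w_aN_a=P_a+1-2s_a\geq P_1+1-2s_1$. Thus (\ref{eqw}) and (\ref{w2}) give
$$
P_1(P_1+1-2\delta s_1)-2(1-\delta)P_1>\frac{6\delta^2}{1+\delta}\,(P_1+1-2s_1).
$$
Dividing by $P_1+1$, we obtain
$$
P_1>\frac{6\delta^2}{1+\delta}+\frac{2(1-\delta)P_1}{P_1+1}-\frac{s_1}{P_1+1}\left(\frac{12\delta^2}{1+\delta}-2\delta P_1\right).
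$$
The right hand side is increasing in $P_1$, and $P_1\geq1$. Hence
$$
P_1>\frac{1+5\delta^2}{1+\delta}-s_1\,\frac{\delta(5\delta-1)}{1+\delta}.
$$
This contradicts (\ref{upper2}), in view of (\ref{poly}) and of
$$
\frac{2(1+2\delta)}{5-2\delta}-\frac{\delta(5\delta-1)}{1+\delta}=\frac{(1-\delta)(2+13\delta-10\delta^2)}{(1+\delta)(5-2\delta)}>0.
$$
Therefore the $w_i$ are all equal, and so are the $z_i$, which completes the proof.
\end{proof}

\end{document}
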